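\documentclass[a4paper,12pt,fleqn,parskip=half-]{scrartcl}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,mathtools,amssymb,amsthm,enumitem}

\providecommand{\R}{\mathbb{R}}
\providecommand{\Rsc}{\mathrm{R}}
\providecommand{\loc}{\mathrm{loc}}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\nm{\lVert}{\rVert}
\DeclarePairedDelimiter\interval{]}{[}
\DeclarePairedDelimiter\Interval{[}{[}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\title{Yamabe flow from a measure and the extinction space of fast diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a non-negative solution of $\partial_tu=\Delta u^m$ on $\R^n$, where $n\geq3$ and $0<m<1$, vanishes in finite time if and only if its initial datum satisfies the inequality $\nm{\varphi}_{L^s(u_0\,dx)}\leq S\nm{\Delta\varphi}_{L^s}$ with $s=\frac1{1-m}$.
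The extinction time is comparable to the best constant.
The same constant, computed on small balls, decides when the solution becomes bounded.
This allows us to characterise the measures from which a smooth Yamabe flow can start on any manifold of dimension $n\geq3$.
On closed manifolds and on $\R^n$, the measure determines the flow.
\end{abstract}

Hamilton's \cite{Hamilton} Yamabe flow $\frac{\partial}{\partial t}g=-\Rsc_g\,g$ moves a Riemannian metric within its conformal class at a speed given by the scalar curvature.
Let $(M,g_M)$ be a connected manifold of dimension $n\geq3$ without boundary and write $g=u^{\frac{4}{n+2}}g_M$.
Up to a constant factor in time, the flow takes the form
\begin{align}\label{eqn:pde}
\partial_tu+Lu^m=0,\qquad L=-\Delta+a,
\end{align}
with $m=\frac{n-2}{n+2}$ and $a=\frac{n-2}{4(n-1)}\Rsc_{g_M}$.
We allow any exponent $0<m<1$ and any $a\in C^\infty(M)$.
In the \emph{Euclidean case} $M=\R^n$, $a=0$, equation \eqref{eqn:pde} is the fast diffusion equation.

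The first existence results on non-compact manifolds, due to Ma and An \cite{MaAn}, required curvature bounds.
Schulz \cite{Schulz1} replaced these by pointwise bounds on the conformal factor, and later treated arbitrary smooth conformally hyperbolic metrics \cite{Schulz2} and complements of submanifolds \cite{Schulz3}.
In dimension two the initial object need not be a metric at all.
Topping and Yin \cite{TY1,TY2} showed that a complete conformal flow is determined by the weak limit of its area measure at time zero, and that every non-trivial Radon measure without atoms occurs.
This suggests two questions about \eqref{eqn:pde}: which measures generate a smooth solution, and which solutions vanish in finite time?

In the Euclidean case, Herrero and Pierre \cite{HP} constructed a global weak solution for every $0\leq u_0\in L^1_{\loc}$.
If $m>m_c=\frac{n-2}{n}$, then non-trivial solutions never vanish, and continuous solutions correspond one-to-one to Radon measures \cite{DK}.
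The Yamabe exponent lies below $m_c$.
With $p_*=\frac n2(1-m)$, the following is known for $m\leq m_c$.
\begin{itemize}
\item A Dirac mass does not diffuse \cite{BF}.
Pierre \cite{Pierre2} identified the measures admitting a weak solution as those which do not charge sets of zero $W^{2,1/(1-m)}$-capacity.
Such a solution may remain unbounded for all time.
\item The solution is locally bounded at positive times if $u_0\in L^p_{\loc}$ with $p>p_*$, see \cite{BV} and the references there.
For borderline data, boundedness can set in after a delay \cite{Vazquez}.
\item If $m<m_c$, the solution vanishes in finite time for $u_0\in L^{p_*}$ \cite{BC1} and even for $u_0$ in the Marcinkiewicz space $L^{p_*,\infty}$.
Conversely, extinction forces $u_0$ to lie in the Morrey space with the same scaling.
V\'azquez \cite[Chapter~5]{Vazquez} proved the last two statements and left open the exact description of the \emph{extinction space}, the set of all data with finite extinction time.
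\end{itemize}
To our knowledge, no necessary and sufficient condition was known for either question in the range $m<m_c$.
We answer both in terms of one quantity.
Throughout, we set
\begin{align*}
s=\frac{1}{1-m},\qquad q=\frac1m,\qquad P=-\Delta+\frac as,
\end{align*}
so that $s$ and $q$ are conjugate exponents.
For the Yamabe flow, $s=\frac{n+2}{4}$.
We write $dx$ for the volume measure of $g_M$ and $\nm{\cdot}_s$ for the norm of $L^s(dx)$, and we identify a function $u_0\geq0$ with the measure $u_0\,dx$.
Given a Radon measure $\mu\geq0$ and an open set $D\subset M$, let $S(\mu,D)\in[0,\infty]$ be the infimum of all $S\geq0$ such that
\begin{align}\label{eqn:Sobolev}
\nm{\varphi}_{L^s(\mu)}\leq S\,\nm{P\varphi}_s\qquad\text{for all }\varphi\in C_c^\infty(D).
\end{align}
The role of the mass of an atom at $x\in M$ is played by
\begin{align*}
\nu_\mu(x)=\lim_{r\searrow0}S\bigl(\mu,B_r(x)\bigr).
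\end{align*}
In the Euclidean case, \emph{the solution} with datum $0\leq u_0\in L^1_{\loc}$ is the increasing limit of the bounded solutions with data $\min\{u_0,j\}1_{B_j(0)}$.
By \cite{HP}, it belongs to $C(\Interval{0,\infty};L^1_{\loc})$, attains $u_0$ and solves \eqref{eqn:pde} in the sense of distributions.

\begin{thm}\label{thm:extinction}
Let $n\geq3$ and $0<m<1$.
There is a constant $C=C(n,m)$ such that for every $0\leq u_0\in L^1_{\loc}(\R^n)$, the solution of $\partial_tu=\Delta u^m$ has the following properties.
\begin{enumerate}[label={\normalfont(\arabic*)}]
\item The extinction time $T=\inf\{t>0\,;\,u(\cdot,t)=0\}\in[0,\infty]$ satisfies
\begin{align*}
S(u_0,\R^n)\leq T\leq C\,S(u_0,\R^n).
\end{align*}
In particular, $u_0$ belongs to the extinction space if and only if $S(u_0,\R^n)<\infty$.
\item The function $u(\cdot,t)$ is unbounded in every neighbourhood of $x$ if $t<\nu_{u_0}(x)$, and bounded in some neighbourhood of $x$ if $t>C\,\nu_{u_0}(x)$.
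\item For all $x\in\R^n$ and $r,t>0$,
\begin{align*}
\nm{u(\cdot,t)}_{L^\infty(B_{r/6}(x))}&\leq C\,(t/r^2)^s&&\text{if }t\geq C\,S(u_0,B_r(x)),\\
\nm{u(\cdot,t)}_{L^\infty(B_{r}(x))}&\geq C^{-1}(t/r^2)^s&&\text{if }t\leq\tfrac12S(u_0,B_r(x)).
\end{align*}
\end{enumerate}
\end{thm}

By a \emph{smooth solution} we mean a positive solution $u\in C^\infty(M\times\interval{0,T})$ of \eqref{eqn:pde}.
For the Yamabe exponent and potential, these are the Yamabe flows in the conformal class of $g_M$.
We call $\mu$ the \emph{initial trace} of $u$ if $\int\psi\,u(\cdot,t)\,dx\to\int\psi\,d\mu$ as $t\searrow0$ for every $\psi\in C_c(M)$.

\begin{thm}\label{thm:trace}
Let $(M,g_M)$ be any connected Riemannian manifold of dimension $n\geq3$ without boundary, let $a\in C^\infty(M)$ and $0<m<1$.
\begin{enumerate}[label={\normalfont(\arabic*)}]
\item Every smooth solution has an initial trace $\mu$, and $\nu_\mu\equiv0$.
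\item Every Radon measure $\mu\neq0$ with $\nu_\mu\equiv0$ is the initial trace of a smooth solution on $M\times\interval{0,S(\mu,M)}$ satisfying $t\,\partial_tu\leq su$.
\item If $M$ is closed, and in the Euclidean case, two smooth solutions with the same initial trace agree as long as both exist.
\item In the Euclidean case, a smooth solution on $\R^n\times\interval{0,T}$ with initial trace $\mu$ satisfies $T\leq C(n,m)\,S(\mu,\R^n)$.
\end{enumerate}
\end{thm}

\begin{rem*}
For the Yamabe flow, the inequality in (2) reads $\Rsc_{g(t)}\geq-\frac1t$.
We do not claim that the flows are complete.
Statement (3) does not extend to all non-compact manifolds; it fails on the Euclidean ball \cite{Schulz2}.
\end{rem*}

\begin{rem*}
Let $m<m_c$ and consider the Euclidean case.
By the capacitary strong type inequality \cite[Chapter 7]{AH}, $S(\mu,\R^n)^s$ is comparable to the supremum of $\mu(K)/\operatorname{cap}(K)$ over compact sets $K$, where $\operatorname{cap}$ is the homogeneous $W^{2,s}$-capacity.
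The Sobolev embedding into Lorentz spaces gives $S(u_0,D)\leq C\nm{u_0}_{L^{p_*,\infty}(D)}^{1-m}$, and bump functions in \eqref{eqn:Sobolev} give the Morrey bound $\mu(B_r(x))\leq CS(\mu,\R^n)^sr^{n-2s}$.
So the earlier conditions are recovered.
Singular measures are allowed as well: by the Sobolev trace theorem, $\nu_\mu\equiv0$ for the volume measure of a compact submanifold of dimension greater than $n-2s$.
For the Yamabe flow this is the threshold $\frac{n-2}{2}$ of \cite{Schulz3}.

The Morrey condition answers neither question.
Suppose that $d=2s$ is an integer, as for the Yamabe flow in even dimensions, and let $1<b<s$.
For $(y,z)\in\R^d\times\R^{n-d}$ let $u_0=\abs y^{-d}\abs{\log\abs y}^{-b}$ if $\abs y<\frac12$, and $u_0=0$ otherwise.
Then $r^{2s-n}\int_{B_r(x)}u_0$ is bounded and tends to zero uniformly as $r\searrow0$.
Let $\varphi$ be the product of a fixed cut-off function in $z$ and a logarithmic one in $y$ which equals $1$ for $\abs y\leq\varepsilon$ and $0$ for $\abs y\geq\sqrt\varepsilon$.
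Then $\nm{\Delta\varphi}_s^s=O(\abs{\log\varepsilon}^{1-s})$ while $\int\abs\varphi^su_0\geq c\abs{\log\varepsilon}^{1-b}$.
Hence $\nu_{u_0}(0)=\infty$, and the solution never becomes bounded.
\end{rem*}

Our strategy has some features in common with that of Schulz \cite{Schulz1}.
There, the flow is built on an exhaustion and is controlled by pointwise comparison with a background metric whose scalar curvature has a sign.
Local estimates are obtained from a Sobolev inequality and from powers of cut-off functions chosen so that the errors can be absorbed, whatever happens at the boundary.
A measure cannot be compared pointwise with a metric, but its potential can.
We carry out a comparison two derivatives lower, for $L^{-1}u$ instead of $u$, and let the background depend on the data.
A Sobolev inequality then turns from a hypothesis into the exact criterion.
Optimising the cut-off function shows that \eqref{eqn:Sobolev} is necessary.
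It is sufficient because it yields a background metric of positive scalar curvature which dominates the potential.

Several ideas are borrowed.
Lemma~\ref{lem:integral} is a variant of the local mass estimate in \cite{HP}, and second order capacities entered this subject in \cite{Pierre2}.
Lemma~\ref{lem:background} is a local form of a theorem of Maz'ya and Verbitsky \cite{MV}, see also \cite{AP,KV}.
The auxiliary function in Lemma~\ref{lem:upper} and the analogy between $\nu_\mu$ and Lelong numbers come from the K\"ahler--Ricci flow \cite{GZ}.
Proving uniqueness by comparing time-shifted potentials goes back to Pierre \cite{Pierre1}; compare also \cite{TY2}.

\section{Local existence}\label{sec:1}

Constants denoted by $C$ depend only on $n$ and $m$ unless stated otherwise.
Fix $x\in M$, let $B_r=B_r(x)$ and use normal coordinates $y$ around $x$.
After rescaling $B_{3r}$ to unit size, the operators $L$ and $P$ converge smoothly to the Euclidean operator $-\Delta$ as $r\searrow0$.
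Hence the following standard estimates hold for all sufficiently small $r$, which we call \emph{admissible}.
In the Euclidean case every radius is admissible.
\begin{enumerate}[label={(B\arabic*)}]
\item\label{B1} In $B_{3r}$, the measure $dx$ is comparable to Lebesgue measure, $\abs a\leq r^{-2}$ and $\abs[\big]{\Delta\abs y^2}\leq C$.
\item\label{B2} The operator $L$ has a positive, symmetric Dirichlet Green function $G$ in $B_{3r}$.
It satisfies $G(y,z)\leq C\abs{y-z}^{2-n}$ and $\abs{\nabla_yG(y,z)}\leq C\abs{y-z}^{1-n}$, and also $G(y,z)\geq C^{-1}\abs{y-z}^{2-n}$ for $y,z\in B_r$.
\item\label{B3} $\nm{\nabla^2\varphi}_s+r^{-1}\nm{\nabla\varphi}_s+r^{-2}\nm\varphi_s\leq C\nm{P\varphi}_s$ for all $\varphi\in C_c^\infty(B_{3r})$.
\end{enumerate}
The quantity $S(\mu,D)^s$ is monotone in $\mu$ and $D$ and subadditive in $\mu$.
By \ref{B3}, every bounded function $v\geq0$ satisfies
\begin{align}\label{eqn:bounded}
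S(v,B_{r})\leq Cr^2\nm v_{L^\infty(B_r)}^{1-m},
\end{align}
and likewise with $B_{2r}$ in place of $B_r$.
If $M$ is non-compact, let $M_1\Subset M_2\Subset\ldots$ be an exhaustion by smooth, connected, relatively compact domains.
If $M$ is closed, let $M_k=M$.

\begin{lem}[Initial data]\label{lem:data}
For every Radon measure $\mu$ there are smooth functions $u_{0,k}\geq\frac1k$ which equal $\frac1k$ outside a compact subset of $M_k$ and converge weakly to $\mu$, such that for every $x\in M$ there is a constant $C_x$ with
\begin{align*}
\limsup_{k\to\infty}S(u_{0,k},B_r(x))\leq C_x\,S(\mu,B_{2r}(x))
\end{align*}
for all sufficiently small $r$.
In the Euclidean case this holds for all $r$ with $C_x=1$.
\end{lem}

\begin{proof}
Let $\{\zeta_i\}$ be a partition of unity with compact supports in a locally finite family of charts.
Mollify each measure $\zeta_i\mu$ in its chart at a scale less than $\frac1k$, so small that the support stays in the chart.
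Multiply the sum of the resulting densities by a cut-off function which is compactly supported in $M_k$ and equals $1$ in $M_{k-1}$, and add $\frac1k$.
This defines $u_{0,k}$.

If $r$ is small and $k$ is large, then only the finitely many indices with $x\in\supp\zeta_i$ contribute in $B_r(x)$, and their charts contain $B_{2r}(x)$.
For $\varphi\in C_c^\infty(B_r(x))$, the integral of $\abs\varphi^s$ against the mollification of $\zeta_i\mu$ is an average of the integrals $\int\abs{\varphi_z}^s\zeta_i\,d\mu$ over translates $\varphi_z\in C_c^\infty(B_{2r}(x))$ of $\varphi$.
By \ref{B3}, we have $\nm{P\varphi_z}_s\leq C_x\nm{P\varphi}_s$ with a constant independent of $r$ and $k$.
The constant $\frac1k$ does not contribute in the limit because of \eqref{eqn:bounded}.
In the Euclidean case we mollify $\mu$ itself and use $\nm{\Delta\varphi_z}_s=\nm{\Delta\varphi}_s$.
\end{proof}

\begin{lem}[Flows on the exhaustion]\label{lem:flows}
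There is a positive solution $u_k$ of \eqref{eqn:pde} with initial value $u_{0,k}$ and boundary value $\frac1k$ which is smooth in $M_k\times\Interval{0,T_k}$, is bounded on bounded time intervals and satisfies
\begin{align}\label{eqn:BC}
t\,\partial_tu_k\leq su_k.
\end{align}
If $M$ is non-compact, then $T_k=\infty$.
If $M$ is closed and $T_k<\infty$, then $\inf u_k=0$.
\end{lem}

\begin{proof}
Let $A=\sup_{M_k}\abs a$.
The function $(\max u_{0,k}^{1-m}+At)^s$ is a supersolution lying above the data.
If $M$ is non-compact, let $0<\phi\leq1$ solve $\Delta\phi=A\phi$ in $M_k$ with boundary value $1$.
Then $L\phi\leq0$, so $\frac1k\phi^q$ is a subsolution lying below the data.
Equation \eqref{eqn:pde} is uniformly parabolic as long as $u$ stays between positive constants, so the assertions on existence follow from standard theory \cite[Chapter V]{LSU}.
For \eqref{eqn:BC} we use the scaling argument of \cite{BC2}.
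If $\lambda>1$, then $\lambda^{-s}u_k(\cdot,\lambda t)$ solves \eqref{eqn:pde} with smaller initial and boundary values.
It therefore lies below $u_k$, and we differentiate at $\lambda=1$.
\end{proof}

\begin{lem}[Lower bound]\label{lem:lower}
Let $D\Subset M$ be a connected open set and let $K\subset D$ be compact.
Let $u>0$ be a smooth solution in $D$ near a time $t\geq\tau>0$, and suppose that $u\leq\Lambda$ and $t\,\partial_tu\leq su$ in $D$ at time $t$.
Then
\begin{align*}
\int_Ku(\cdot,t)\,dx\leq C'\min_Ku^m(\cdot,t),
\end{align*}
where $C'$ depends on $K,D,\Lambda,\tau$ and the equation, but not on $u$.
\end{lem}

\begin{proof}
The function $f=u^m(\cdot,t)$ satisfies $Lf=-\partial_tu\geq-\frac s\tau\Lambda^{1-m}f$.
The weak Harnack inequality \cite[Theorem 8.18]{GT}, applied along chains of balls, gives $\int_Kf\,dx\leq C'\min_Kf$.
It remains to note that $u\leq\Lambda^{1-m}f$.
\end{proof}

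\section{Potential estimates}\label{sec:2}

The estimates in this section are local and do not refer to boundary data.
We begin with the one showing that \eqref{eqn:Sobolev} is necessary.

\begin{lem}[Integral estimate]\label{lem:integral}
Let $0\leq u\in C([t_1,t_2];L^1_{\loc}(D))$ solve \eqref{eqn:pde} in the sense of distributions.
Then, for every $\varphi\in C_c^\infty(D)$,
\begin{align*}
\nm\varphi_{L^s(u(\cdot,t_1))}\leq\nm\varphi_{L^s(u(\cdot,t_2))}+(t_2-t_1)\nm{P\varphi}_s.
\end{align*}
\end{lem}

\begin{proof}
The function $F_\varepsilon(\xi)=(\xi^2+\varepsilon^2)^{s/2}-\varepsilon^s$ is smooth and convex and vanishes at $0$.
Hence $F_\varepsilon(\varphi)$ is a test function, and
\begin{align*}
L\bigl(F_\varepsilon(\varphi)\bigr)\leq-F_\varepsilon'(\varphi)\Delta\varphi+aF_\varepsilon(\varphi)
\longrightarrow s\abs\varphi^{s-2}\varphi\,P\varphi
\end{align*}
uniformly as $\varepsilon\searrow0$.
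Let $J(t)=\int\abs\varphi^su(\cdot,t)\,dx$.
Since $s-1=ms$, H\"older's inequality gives
\begin{align*}
J(t')-J(t)\geq-s\int_t^{t'}\!\!\int_D\bigl(\abs\varphi^su\bigr)^m\abs{P\varphi}\,dx\,d\tau
\geq-s\nm{P\varphi}_s\int_t^{t'}J^m\,d\tau
\end{align*}
for $t<t'$.
As $J$ is continuous, $(J+\delta)^{1/s}+t\nm{P\varphi}_s$ is non-decreasing for every $\delta>0$.
We let $\delta\searrow0$.
\end{proof}

Together with \eqref{eqn:bounded}, this shows that every solution with initial trace $\mu$ satisfies
\begin{align}\label{eqn:necessary}
S(\mu,B_r)\leq t+Cr^2\nm{u(\cdot,t)}^{1-m}_{L^\infty(B_r)}
\end{align}
for admissible $r$.
For the converse we use a negative power of a cut-off function as a barrier, in the manner of Keller and Osserman.
Let $r$ be admissible and define in $B_r\times\interval{0,\infty}$
\begin{align*}
\varrho=r-\frac{\abs y^2}{r},\qquad\Phi=\kappa\,t^s\varrho^{2-2s}.
\end{align*}
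By \ref{B1}, there is a constant $C_1$ with $\abs{L\Phi}\leq C_1\varrho^{-2}\Phi$.
We fix $\kappa=\kappa(n,m)$ such that $s\kappa>(C_1\kappa)^m$.
Then
\begin{align}\label{eqn:Phi}
\partial_t\Phi=\frac{s\Phi}{t}=s\kappa\Bigl(\frac{t}{\varrho^2}\Bigr)^{s-1}>\abs{L\Phi}^m.
\end{align}

\begin{lem}[Barrier]\label{lem:barrier}
Let $w\in C(\overline{B_r}\times[0,T])$ be of class $C^{2;1}$ in $B_r\times\mathopen]0,T]$ and satisfy $\partial_tw\leq(-Lw)_+^m$.
If $w(\cdot,0)<\Phi(\cdot,\tau)$ for some $\tau>0$, then $w(\cdot,t)<\Phi(\cdot,t+\tau)$ for all $t\in[0,T]$.
In particular, $w(\cdot,0)\leq0$ implies $w\leq\Phi$.
\end{lem}

\begin{proof}
The barrier tends to infinity at $\partial B_r$.
If the claim fails, there is a first time at which the two functions touch, and they do so at an interior point.
There, $\partial_tw\geq\partial_t\Phi$ and $-Lw\leq-L\Phi$, which contradicts \eqref{eqn:Phi}.
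\end{proof}

Next we construct the background.
For the Yamabe flow, the last inequality in \eqref{eqn:background} says that the metric $V^{\frac4{n-2}}g_M$ has scalar curvature at least a constant times $S^{-q}$.

\begin{lem}[Background metric]\label{lem:background}
Let $r$ be admissible, let $u_0$ be smooth and positive on $\overline{B_{2r}}$ and let $S=S(u_0,B_{2r})\in\interval{0,\infty}$.
Then there are $W_0,V\in C(\overline{B_r})\cap C^\infty(B_r)$ such that
\begin{align}\label{eqn:background}
LW_0=u_0,\qquad LV>0,\qquad0<W_0\leq V\leq C_2\,S\,(LV)^m\qquad\text{in }B_r,
\end{align}
where $C_2$ depends only on $n$ and $m$.
\end{lem}

\begin{proof}
We also write $G$ for the integral operator with kernel $G$.
Let $\sigma=1_{B_r}u_0\,dx$ and $W_0=G\sigma$.
It suffices to prove
\begin{align}\label{eqn:pointwise}
G(1_{B_r}W_0^q)\leq CS^qW_0\qquad\text{in }B_r.
\end{align}
Indeed, $V=W_0+S^{-q}G(1_{B_r}W_0^q)$ then satisfies $W_0\leq V\leq CW_0$ and $LV\geq S^{-q}W_0^q$.

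\emph{Step 1.}
Let $\zeta\in C_c^\infty(B_{2r})$ be a cut-off function with $\zeta=1$ in $B_r$ and $r\abs{\nabla\zeta}+r^2\abs{\Delta\zeta}\leq C$.
Given $h\in C_c^\infty(B_{3r})$, the kernel bounds in \ref{B2} imply $\nm{Gh}_s\leq Cr^2\nm h_s$ and $\nm{\nabla Gh}_s\leq Cr\nm h_s$.
Since $P=L-ma$, we have
\begin{align*}
P(\zeta\,Gh)=\zeta h-ma\,\zeta\,Gh-2\langle\nabla\zeta,\nabla Gh\rangle-Gh\,\Delta\zeta,
\end{align*}
and therefore $\nm{P(\zeta\,Gh)}_s\leq C\nm h_s$.
Now \eqref{eqn:Sobolev} yields $\nm{Gh}_{L^s(\sigma)}\leq CS\nm h_s$.
For any Borel set $E\subset B_r$ we obtain
\begin{align*}
\int h\,G(1_E\sigma)\,dx=\int_EGh\,d\sigma\leq CS\,\sigma(E)^{\frac1q}\nm h_s,
\end{align*}
and by duality
\begin{align}\label{eqn:dual}
\int_{B_{3r}}G(1_E\sigma)^q\,dx\leq CS^q\sigma(E).
\end{align}

\emph{Step 2.}
Fix $y\in B_r$.
For $j\geq0$ let
\begin{align*}
\ell_j=2^{1-j}r,\qquad E_j=\{z\in B_r\,;\,\abs{z-y}<\ell_j\},\qquad\alpha_j=\ell_j^{2-n}\sigma(E_j).
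\end{align*}
Then $E_0=B_r$, and the volume of $E_j$ is comparable to $\ell_j^n$.
By \ref{B2}, the kernel $G(y,\cdot)$ is comparable to $\sum_j\ell_j^{2-n}1_{E_j}$ in $B_r$.
Hence
\begin{align}\label{eqn:dyadic}
\sum_{j\geq0}\alpha_j\leq CW_0(y),\qquad
G(1_{B_r}W_0^q)(y)\leq C\sum_{j\geq0}\ell_j^{2-n}\int_{E_j}W_0^q\,dx.
\end{align}
Moreover, $G(1_{E_j}\sigma)\geq C^{-1}\alpha_j$ in $E_j$.
Inserting this into \eqref{eqn:dual} gives
\begin{align}\label{eqn:Morrey}
\ell_j^2\alpha_j^q\leq CS^q\alpha_j.
\end{align}

\emph{Step 3.}
By \eqref{eqn:dual}, the term with $j=0$ in the last sum of \eqref{eqn:dyadic} is at most $CS^q\alpha_0$.
Let $j\geq1$.
If $z\in E_j$ and $z'\in B_r\setminus E_{j-1}$, then $\abs{z-z'}\geq\frac12\abs{y-z'}$.
Consequently,
\begin{align*}
W_0\leq G(1_{E_{j-1}}\sigma)+C\sum_{i<j}\alpha_i\qquad\text{in }E_j.
\end{align*}
H\"older's inequality gives $(\sum_{i<j}\alpha_i)^q\leq C\sum_{i<j}2^{j-i}\alpha_i^q$.
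Using \eqref{eqn:dual} for $E_{j-1}$, the identity $\ell_j^2=4^{i-j}\ell_i^2$ and then \eqref{eqn:Morrey}, we find
\begin{align*}
\ell_j^{2-n}\int_{E_j}W_0^q\,dx
&\leq CS^q\alpha_{j-1}+C\sum_{i<j}2^{i-j}\ell_i^2\alpha_i^q
\leq CS^q\sum_{i<j}2^{i-j}\alpha_i.
\end{align*}
We sum over $j$, and \eqref{eqn:pointwise} follows from \eqref{eqn:dyadic}.
\end{proof}

\begin{lem}[Upper bound]\label{lem:upper}
There is a constant $C_0=C_0(n,m)$ with the following property.
Let $r$ be admissible and let $u$ be a positive solution of \eqref{eqn:pde} which is smooth on $\overline{B_{2r}}\times[0,T]$, with initial value $u_0$.
Then
\begin{align*}
u(\cdot,t)\leq C_0\Bigl(\frac t{r^2}\Bigr)^s\quad\text{in }B_{r/2}
\qquad\text{whenever }C_0\,S(u_0,B_{2r})\leq t\leq T.
\end{align*}
\end{lem}

\begin{proof}
Let $S$, $W_0$ and $V$ be as in Lemma~\ref{lem:background} and set $t_0=sC_2S$.
We may assume $T\geq2t_0$.
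In $B_r$ we consider the potential
\begin{align*}
W(\cdot,t)=W_0-\int_0^tu^m\,d\tau,\qquad\text{which satisfies}\quad LW=u,\quad\partial_tW=-u^m.
\end{align*}

\emph{Step 1.}
We claim that $\abs W\leq\Phi$ for $t\geq t_0$.
The function $w=-W$ satisfies $\partial_tw=(-Lw)^m$ and $w(\cdot,0)\leq0$, so $-W\leq\Phi$ by Lemma~\ref{lem:barrier}.
For the other inequality we let the background shrink to zero.
The function $\theta(t)=(1-t/t_0)_+^s$ is of class $C^1$ and solves $\theta'=-\theta^m/(C_2S)$.
Let $w=W-\theta V$.
By \eqref{eqn:background} and the subadditivity of $\xi\mapsto\xi^m$,
\begin{align*}
\partial_tw=\frac{\theta^mV}{C_2S}-u^m\leq(\theta\,LV)^m-(LW)^m\leq(-Lw)_+^m.
\end{align*}
Since $w(\cdot,0)=W_0-V\leq0$, Lemma~\ref{lem:barrier} gives $W\leq\theta V+\Phi$.
The claim follows because $\theta$ vanishes for $t\geq t_0$.

\emph{Step 2.}
The operator $\square=\partial_t+mu^{m-1}L$ satisfies $\square u^m=0$ and $\square W=-(1-m)u^m$.
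Hence,
\begin{align*}
H=(t-t_0)u^m+sW\qquad\text{solves}\qquad\square H=0.
\end{align*}
Fix $\Lambda>s$, depending only on $n$ and $m$, such that $mC_1<s\,((\Lambda-s)\kappa)^{q-1}$.
We claim that $H<\Lambda\Phi$ in $B_r\times[t_0,T]$.
This holds at time $t_0$ by step 1, and it holds near $\partial B_r$.
Suppose that it fails, and consider a point of contact at the first time at which it does.
There, step 1 implies
\begin{align*}
t\,u^m\geq\Lambda\Phi-sW\geq(\Lambda-s)\Phi.
\end{align*}
We divide by $t$ and raise to the power $q-1$.
Since $(s-1)(q-1)=1$, the result is
\begin{align*}
u^{1-m}\geq\bigl((\Lambda-s)\kappa\bigr)^{q-1}\frac t{\varrho^2}.
\end{align*}
At the same point, $\partial_tH\geq\Lambda\partial_t\Phi$ and $LH\geq\Lambda L\Phi\geq-\Lambda C_1\varrho^{-2}\Phi$.
This leads to the contradiction
\begin{align*}
0=\square H\geq\frac{\Lambda\Phi}{t}\Bigl(s-mC_1\bigl((\Lambda-s)\kappa\bigr)^{1-q}\Bigr)>0.
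\end{align*}
Thus $(t-t_0)u^m\leq(\Lambda+s)\Phi$.
For $t\geq2t_0$ we conclude $u\leq C(t/\varrho^2)^s$, and $\varrho\geq\frac34r$ in $B_{r/2}$.
\end{proof}

\section{Initial traces}\label{sec:3}

\begin{lem}[Existence of the trace]\label{lem:trace}
Every smooth solution $u$ has an initial trace, and $\int_Ku(\cdot,t)\,dx$ stays bounded as $t\searrow0$ for every compact set $K\subset M$.
\end{lem}

\begin{proof}
The bound follows from Lemma~\ref{lem:integral} with $t_2$ fixed and $\varphi=1$ on $K$.
For $\psi\in C_c^\infty(M)$, it implies that
\begin{align}\label{eqn:Lipschitz}
\abs[\Big]{\frac{d}{dt}\int\psi\,u\,dx}\leq\sup\abs{L\psi}\int_{\supp\psi}(1+u)\,dx
\end{align}
is bounded near $t=0$.
Hence $\int\psi\,u\,dx$ converges as $t\searrow0$.
The limit is a non-negative distribution, that is, a Radon measure.
By the local mass bound, the convergence extends to all $\psi\in C_c(M)$.
\end{proof}

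\begin{lem}[Uniqueness]\label{lem:uniqueness}
Suppose that $M$ is closed or that we are in the Euclidean case.
Then two smooth solutions $u$ and $v$ on $M\times\interval{0,T}$ with the same initial trace $\mu$ coincide.
In the Euclidean case, $\mu\neq0$.
\end{lem}

\begin{proof}
Let $F_u(t)=\int_0^tu^m\,d\tau$ and define $F_v$ in the same way.
By Lemma~\ref{lem:trace}, these are continuous curves in $L^1_{\loc}(M)$ starting at zero, and
\begin{align*}
LF_u(t)=\mu-u(\cdot,t),\qquad LF_v(t)=\mu-v(\cdot,t)
\end{align*}
in the sense of distributions.
Fix $0<\varepsilon<T'<T$.
For $0<\delta<\varepsilon$ and $0\leq t\leq T'-\varepsilon$ let $w_\delta(\cdot,t)=F_v(t+\delta)-F_u(t+\varepsilon)$.
The measure cancels in the difference, and we have
\begin{align}\label{eqn:difference}
\begin{split}
-Lw_\delta&=v(\cdot,t+\delta)-u(\cdot,t+\varepsilon),\\
\partial_tw_\delta&=v^m(\cdot,t+\delta)-u^m(\cdot,t+\varepsilon).
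\end{split}
\end{align}
In particular, $w_\delta$ has a smooth representative.

\emph{Step 1.}
At $t=0$ we have $Lw_\delta\leq u(\cdot,\varepsilon)$ and $(w_\delta)_+\leq F_v(\delta)$ almost everywhere.
Let $K$ be compact.
The local maximum principle \cite[Theorem 9.20]{GT} gives
\begin{align*}
w_\delta(x,0)\leq C'\ell^{-n}\int_{B_\ell(x)}F_v(\delta)\,dx+C'\ell^2\sup_{B_\ell(x)}u(\cdot,\varepsilon)
\end{align*}
for all $x\in K$ and all small $\ell>0$, with $C'$ independent of $x$, $\ell$ and $\delta$.
Letting first $\delta\searrow0$ and then $\ell\searrow0$, we obtain
\begin{align}\label{eqn:initial}
\limsup_{\delta\searrow0}\max_Kw_\delta(\cdot,0)\leq0.
\end{align}

\emph{Step 2.}
We claim that $F_v(t)\leq F_u(t+\varepsilon)$ almost everywhere.
In the Euclidean case, \eqref{eqn:difference} implies $\partial_tw_\delta\leq(-Lw_\delta)_+^m$.
Given $r>0$, estimate \eqref{eqn:initial} shows that $w_\delta(\cdot,0)<\Phi(\cdot,1)$ in $B_r$ for small $\delta$.
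By Lemma~\ref{lem:barrier},
\begin{align*}
F_v(t)-F_u(t+\varepsilon)\leq\kappa(t+1)^s\varrho^{2-2s}\qquad\text{almost everywhere in }B_r.
\end{align*}
The right-hand side tends to zero locally uniformly as $r\to\infty$.

If $M$ is closed, we use concavity in \eqref{eqn:difference} to get $\partial_tw_\delta\leq-m\,u^{m-1}(\cdot,t+\varepsilon)Lw_\delta$.
The coefficient is bounded independently of $\delta$, since $u$ has a positive minimum on $M\times[\varepsilon,T']$.
The maximum principle gives $w_\delta\leq e^{C't}\max(w_\delta(\cdot,0))_+$ with $C'$ independent of $\delta$, and the claim follows from \eqref{eqn:initial}.

We let $\varepsilon\searrow0$ and exchange the roles of $u$ and $v$.
This yields $F_u=F_v$ and hence $u=v$.
Finally, the argument in the Euclidean case does not use the positivity of $u$.
If $\mu=0$, we may apply it with $u\equiv0$ and obtain $F_v\leq0$, which is impossible.
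\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extinction}]
We begin with (3).
The lower bound is a consequence of \eqref{eqn:necessary}.
For the upper bound, we show that
\begin{align}\label{eqn:smoothing}
u(\cdot,t)\leq C_0(t/r^2)^s\quad\text{almost everywhere in }B_{r/2}(x)\quad\text{if }t>C_0S(u_0,B_{3r}(x)).
\end{align}
By the definition of $u$ and the monotonicity of $S$, we may assume that $u_0$ is bounded with compact support.
Let $\tilde u_{0,k}$ be the mollification of $u_0$ at scale $\frac1k$, and let $v_k$ be the bounded solution on $\R^n$ with datum $\tilde u_{0,k}+\frac1k$.
It satisfies $v_k\geq\frac1k$ and is smooth up to $t=0$.
The comparison principle and the $L^1$-contraction for bounded solutions give
\begin{align*}
\nm{(u-v_k)_+(\cdot,t)}_{L^1}\leq\nm{u_0-\tilde u_{0,k}}_{L^1}\to0.
\end{align*}
As in Lemma~\ref{lem:data}, we have $\limsup_kS(v_k(\cdot,0),B_{2r}(x))\leq S(u_0,B_{3r}(x))$.
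Hence Lemma~\ref{lem:upper} applies to $v_k$ at time $t$ for large $k$, and \eqref{eqn:smoothing} follows.
Replacing $r$ by $r/3$ proves (3).

Statement (2) follows from \eqref{eqn:necessary} and \eqref{eqn:smoothing} by letting $r\searrow0$.
If $u(\cdot,t)=0$, then Lemma~\ref{lem:integral} gives $S(u_0,\R^n)\leq t$.
If $t>C_0S(u_0,\R^n)$, then \eqref{eqn:smoothing} holds for every $r$, and letting $r\to\infty$ shows that $u(\cdot,t)=0$.
This proves (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
The trace exists by Lemma~\ref{lem:trace}.
Letting first $r\searrow0$ and then $t\searrow0$ in \eqref{eqn:necessary} shows that $\nu_\mu\equiv0$, which proves (1).
Statement (3) is Lemma~\ref{lem:uniqueness}.

For (2), let $u_k$ be the flows from Lemma~\ref{lem:flows}.
Since $\mu\neq0$, we have $S(\mu,M)>0$.
Fix $0<T<S(\mu,M)$ and choose $\varphi\in C_c^\infty(M)$ with $\nm\varphi_{L^s(\mu)}>T\nm{P\varphi}_s$.
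By Lemma~\ref{lem:integral} and the weak convergence of $u_{0,k}$, there is $c>0$ such that for large $k$
\begin{align}\label{eqn:mass}
\int\abs\varphi^su_k(\cdot,t)\,dx\geq c\qquad\text{for all }t\leq T\text{ with }t<T_k.
\end{align}
If $M$ is closed and $T_k\leq T$, then \eqref{eqn:mass} and Lemma~\ref{lem:lower} bound $u_k$ away from zero on $M\times\Interval{T_k/2,T_k}$, contrary to Lemma~\ref{lem:flows}.
So $T_k>T$ in all cases.

Let $x\in M$ and $0<\tau<T$.
Since $\nu_\mu(x)=0$, Lemma~\ref{lem:data} provides an admissible radius $r$ with $C_0S(u_{0,k},B_{2r}(x))\leq\tau$ for large $k$.
By Lemma~\ref{lem:upper}, the functions $u_k$ are bounded in $B_{r/2}(x)\times[\tau,T]$ independently of $k$.
Thus they are locally uniformly bounded in $M\times\mathopen]0,T]$.
Combining \eqref{eqn:BC}, \eqref{eqn:mass} and Lemma~\ref{lem:lower}, we see that they are also locally uniformly bounded away from zero.
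Interior H\"older and Schauder estimates \cite{LSU} and a diagonal argument yield a subsequence which converges locally smoothly to a smooth solution $u$ on $M\times\interval{0,S(\mu,M)}$.
Inequality \eqref{eqn:BC} passes to the limit.

Lemma~\ref{lem:integral} with $t_2=\tau$ bounds the mass of $u_k(\cdot,t)$ on compact sets, uniformly in $k$ and $t\in[0,\tau]$.
By \eqref{eqn:Lipschitz}, we obtain $\abs{\int\psi\,(u_k(\cdot,t)-u_{0,k})\,dx}\leq C_\psi t$ for $\psi\in C_c^\infty(M)$ and $t\leq\tau$.
Letting $k\to\infty$ shows that $u$ has initial trace $\mu$.

For (4), let $u$ be a smooth solution on $\R^n\times\interval{0,T}$ with initial trace $\mu$.
Then $\mu\neq0$ and $\nu_\mu\equiv0$.
By the above and by uniqueness, $u_k\to u$ on some interval $\mathopen]0,\tau]$.
Fix $\tau<T'<T$ and any $0\neq\varphi\in C_c^\infty(\R^n)$.
There is $c>0$ with $\nm\varphi_{L^s(u(\cdot,t))}\geq3c$ for all $t\in[\tau,T']$.
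If $u_k\to u$ up to a time $t$ in this interval, then Lemma~\ref{lem:integral} gives $\nm\varphi_{L^s(u_k)}\geq c$ on $[t,t+c/\nm{\Delta\varphi}_s]$ for large $k$.
So the compactness argument and uniqueness extend the convergence by the fixed time $c/\nm{\Delta\varphi}_s$, or up to $T'$.
After finitely many steps we have $u_k\to u$ on $\mathopen]0,T']$.
If $T'>C_0S(\mu,\R^n)$, then Lemmata~\ref{lem:data} and~\ref{lem:upper} imply $u(0,T')\leq C_0(T'/r^2)^s$ for every $r>0$.
This contradicts $u>0$.
Hence $T\leq C_0S(\mu,\R^n)$.
\end{proof}

\end{document}
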